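# Dimension growth and real variations of stability for all conical symplectic resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bezrukavnikov and Losev proved that the dimension of a modular irreducible representation of a semisimple Lie algebra grows like $p^d$, where $2d$ is the Gelfand–Kirillov dimension of a primitive quotient in characteristic zero. They deduced that wall-crossing for the Springer resolution is governed by the order of vanishing of a central charge, and they predicted both statements in general. We prove both for every conical symplectic resolution. In particular, every such resolution carries a real variation of stability conditions coming from quantization in characteristic $p$, as conjectured by Bezrukavnikov and Okounkov.

## 1. Introduction

Let $\pi:X\to Y$ be a conical symplectic resolution over $\mathbb C$ of dimension $2n$. Thus $Y$ is a normal affine variety with a contracting $\mathbb G_m$-action, $\pi$ is an equivariant projective resolution, and $X$ has a symplectic form of degree $\ell>0$.

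Let $\Lambda\subset\operatorname{Pic}X$ be a complement to the torsion, so that $\Lambda_{\mathbb C}=H^2(X,\mathbb C)$. Each $\lambda\in\Lambda_{\mathbb C}$ defines a quantization $\mathcal D_\lambda$ of $X$, with algebra of global sections $A_\lambda$. Examples include central reductions of enveloping algebras and of finite W-algebras, spherical Cherednik algebras of type A, and quantized quiver varieties.

We spread everything out over a finitely generated subring $R\subset\mathbb C$, which we enlarge finitely many times. A *modular point* is a homomorphism $R\to k=\overline{\mathbb F}_p$.

**Theorem 1 (dimension growth).** *Let $\lambda\in\Lambda_{\mathbb Q}$. After enlarging $R$, there is a constant $C$ such that the following holds for every modular point and every simple $A_{\lambda,k}$-module $L$. Among the primitive ideals of $A_\lambda$ whose reductions annihilate $L$ there is a largest one, $P$, and*
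$$C^{-1}p^{d}\le \dim L\le Cp^{d},\qquad d=\tfrac12\operatorname{GKdim}(A_\lambda/P).$$

For a complex $M$ of coherent sheaves supported on a fibre of $\pi$, put
$$\langle M,\gamma\rangle=\int \operatorname{ch}(M)\sqrt{\operatorname{td}_X}\,\gamma,\qquad Z_x(M)=\langle M,e^x\rangle\quad(x\in\Lambda_{\mathbb R}).$$
Let $\Phi\subset\Lambda^*$ be the equations of Namikawa's walls (see §2.1).

**Theorem 2 (real variation of stability).** *There is an integer $N>0$ with the following property. Let $\Sigma\subset\Lambda_{\mathbb R}$ be the union of the hyperplanes $\alpha(x)\in\frac1N\mathbb Z$, $\alpha\in\Phi$. To each component $\Delta$ of its complement (an alcove) one can attach a bounded t-structure on $\mathcal C=D^b_{\pi^{-1}(0)}(\operatorname{Coh}X)$, with finite length heart $\mathcal H_\Delta$, so that:*

1. *$Z_x(M)>0$ for $x\in\Delta$ and $0\ne M\in\mathcal H_\Delta$. Also $\mathcal H_{\Delta+\eta}=\mathcal H_\Delta\otimes\mathcal O(-\eta)$ for $\eta\in\Lambda$.*
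2. *Let $x\in\Lambda_{\mathbb R}$ be any point and $\xi$ an ample class. Let $\mathcal H^\pm$ be the hearts of the alcoves $\Delta^\pm$ containing $x\pm\varepsilon\xi$ for small $\varepsilon>0$. Put*
$$\mathcal H^\pm_e=\{M\in\mathcal H^\pm: Z_{x+t\xi}(M)=O(t^e)\text{ as }t\to0\}.$$
*These are Serre subcategories, and $\mathcal H^+_e$ and $\mathcal H^-_e$ generate the same triangulated subcategory $\mathcal C_e$. In $\mathcal C_e/\mathcal C_{e+1}$,*
$$\mathcal H_e^-/\mathcal H^-_{e+1}=(\mathcal H_e^+/\mathcal H^+_{e+1})[e].$$

For $x$ general on a wall, these are the axioms of a real variation of stability conditions [ABM, Definition 1], directed to the anti-ample cone. For arbitrary $x$, part 2 is the strengthening to faces of any codimension proposed in [ABM, Remark 6].

At a modular point, let $X'\to Y'$ be the Frobenius twist of $X_k\to Y_k$. Put $\mathcal C_y=D^b_{\pi^{-1}(y)}(\operatorname{Coh}X')$ for $y\in Y'(k)$. Let $\psi$ multiply classes of codimension $i$ by $p^{-i}$.

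**Theorem 3 (modular realization).** *After enlarging $R$, there is a constant $C_1$ such that the following holds for every modular point and every $y$.*

1. *For $\lambda\in\Lambda$, the reduction of $\mathcal D_\lambda$ is an Azumaya algebra on $X'$. It has a splitting bundle $\mathcal E_\lambda$ over the henselization of $Y'$ at $y$.*
2. *Let $\Delta_p$ be the set of $\lambda\in\Lambda\cap p\Delta$ at distance at least $C_1$ from $p\Sigma$. For $\lambda\in\Delta_p$, the functor $M\mapsto M_\lambda=R\Gamma(\mathcal E_\lambda\otimes M)$ identifies $\mathcal C_y$ with the category of complexes of $A_{\lambda,k}$-modules having finite-dimensional cohomology supported at $y$.*
3. *For suitably normalized $\mathcal E_\lambda$, the resulting t-structure depends only on $\Delta$, and these t-structures satisfy the conclusions of Theorem 2. For $M$ in the heart,*
$$\dim M_\lambda=p^n\big\langle M,\ e^{\lambda/p}\,\psi\sqrt{\operatorname{td}_X}\big\rangle .$$

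### Previous results

For the Springer resolution and regular $\lambda$, Theorem 1 is the main result of Bezrukavnikov and Losev [BL]. Their proof uses Kazhdan–Lusztig cells, category $\mathcal O$ and tensor products with finite-dimensional modules. None of these is available in general.

Theorems 2 and 3 were known for the Springer resolution and Slodowy varieties [BMR, ABM, BL]. Other families have been treated by explicit methods: certain Hilbert schemes of two points [Z], hypertoric varieties [H] and Coulomb branches [W]. The general case is part of the Bezrukavnikov–Okounkov conjecture [ABM, Conjecture 1].

For general $X$, quantizations in characteristic $p$ were constructed in [BK2] (see also [BV]), and tilting bundles in [Ka2]. Assuming that slices to symplectic leaves are conical, Losev proved perversity of wall-crossing in characteristic zero [L2] and localization outside finitely many hyperplanes [L3]. Splitting results for Hamiltonian reductions are in [KT].

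What is new for general $X$ is the lower bound on dimensions, the strict positivity of $Z$, and the equality of three numbers: the order of vanishing of $Z$, the perverse shift, and $n-d$. We need no torus action, no presentation as a quotient and no hypothesis on slices.

### Scope

In [ABM] the central charge is written as $\chi(M\otimes\mathcal O(x))$, that is, with $\operatorname{td}$ in place of $\sqrt{\operatorname{td}}$. The two agree on Slodowy varieties, where $\operatorname{td}=1$. In general the square root is needed. On $T^*\mathbb P^2$, the sheaf $\mathcal O_{\mathbb P^2}(-1)$ is shifted by $2$ across a wall. It has $Z_x=(x+\frac12)^2/2$, whereas its Hilbert polynomial has only simple zeros.

We do not prove the parts of [ABM, Conjecture 1] concerning the action of the fundamental groupoid, the quantum connection, or independence of the t-structures from $p$. Our $\Sigma$ may contain superfluous walls. We do not treat singularities without a symplectic resolution.

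### Method

An effective simplicity statement shows that all modules have dimension at least $cp^n$ deep inside an alcove (§5). This gives splitting and positivity. As $p\to\infty$, the normalized rank of a matrix acting on a simple module tends to a Goldie rank (§7). This allows us to replace an arbitrary simple module by one at a general point of an associated variety, where semismallness and positivity determine its central charge.

## 2. Preliminaries

### 2.1. Facts used

Fix a basis $\theta_1,\theta_2,\dots$ of $\Lambda$ consisting of ample equivariant line bundles. Let $\Lambda^+$ be the monoid that they span.

**(F1)** The map $\pi$ is semismall and $Y$ has finitely many symplectic leaves [Ka1]. Nef line bundles on $X$ have no higher cohomology.

**(F2)** [N1, N2] There is a universal graded symplectic deformation $\mathcal X\to\mathfrak P=\Lambda_{\mathbb C}$, where linear functions on $\mathfrak P$ have degree $\ell$. It is projective over an affine cone $\mathcal Y$, and line bundles extend uniquely to it. There is a finite set $\Phi\subset\Lambda^*$ of forms, positive on the ample cone, such that $\mathcal X\to\mathcal Y$ is an isomorphism where $\prod_{\alpha\in\Phi}\alpha\neq0$.

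**(F3)** [BK1; L1, §2.3; BPW, §§3, 5, 6.3] The family $\mathcal X/\mathfrak P$ has a canonical graded quantization $\mathcal Q_0$ over $\mathbb C[[\hbar]]$, with $\deg\hbar=\ell$. It has a $\mathbb C[\mathfrak P]$-linear anti-involution $\sigma$ which is the identity modulo $\hbar$ and sends $\hbar$ to $-\hbar$. Each $\mathcal O(\eta)$ quantizes, uniquely up to unique isomorphism, to a graded bimodule $\mathcal Q_\eta$ with
$$[a,u]=\hbar\,a(\eta)\,u\qquad(a\in\Lambda^*,\ u\in\mathcal Q_\eta).$$
By uniqueness, $\mathcal Q=\bigoplus_\eta\mathcal Q_\eta$ is a sheaf of algebras and $\sigma$ extends to it.

**(F4)** [Ka2, Theorems 1.4, 1.8] The variety $X$ has an equivariant tilting generator. Its indecomposable summands $V_i$ are therefore vector bundles without higher self-extensions, and their classes span the image of $K^{\mathbb G_m}(X)$ in $K(X)$.

**(F5)** [ES, Losev's appendix] Each $A_\lambda$ has finitely many prime ideals, all primitive. Their associated varieties are unions of leaves, so have even dimension.

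### 2.2. Spreading out

Let $\mathcal R$ be the algebra of $\mathbb G_m$-finite global sections of $\bigoplus_{\eta\in\Lambda^+}\mathcal Q_\eta$. Then $\mathcal R/\hbar$ is the finitely generated ring $S=\bigoplus_{\Lambda^+}H^0(\mathcal X,\mathcal O(\eta))$. Hence $\mathcal R$ is finitely presented. It has a $\sigma$-stable form $\mathcal R_R$, flat over $R[\hbar]$, with $\mathcal R_R/\hbar=S_R$. Ore localization of the rings $\mathcal R_R/\hbar^m$ gives a form of the whole sheaf $\mathcal Q$ over $R$, and hence over any $R$-algebra.

We enlarge $R$ so that $2\ell$ is invertible. We also arrange that semismallness, the last assertion of (F2), cohomology vanishing for $\Lambda^+$, and Ext vanishing for the $V_i$ hold over every field over $R$.

A *parameter* is an element of $\mathfrak P$ when we work over $\mathbb C$, and an element of $\Lambda$ at a modular point. Put
$$\mathcal D^\hbar_{\lambda+\eta,\lambda}=\mathcal Q_\eta\Big/\sum_{a\in\Lambda^*}\mathcal Q_\eta\,(a-\hbar\,a(\lambda)).$$
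We write $\mathcal D_{\mu\lambda}$ for the specialization at $\hbar=1$, and $\mathcal D_\lambda=\mathcal D_{\lambda\lambda}$. Over $\mathbb C$ these are the usual filtered sheaves in the conical topology, and "coherent" means "having a good filtration". At a modular point they are defined in §3.

In both cases $\mathcal D_{\mu\lambda}$ is an invertible $(\mathcal D_\mu,\mathcal D_\lambda)$-bimodule. Its cohomology is the $\mathbb G_m$-finite part of the cohomology of $\mathcal D^\hbar_{\mu\lambda}$, taken modulo $\hbar-1$. Put $A_{\mu\lambda}=\Gamma(\mathcal D_{\mu\lambda})$. If $\mu-\lambda\in\Lambda^+$, there is no higher cohomology and $\operatorname{gr}A_{\mu\lambda}=H^0(X,\mathcal O(\mu-\lambda))$.

A *quantization* of an equivariant vector bundle $V$ is a graded, $\hbar$-flat, complete right $\mathcal D^\hbar_\lambda$-module that reduces to $V$. It is locally projective. Each $V_i$ has a quantization $\mathcal V_i$ over any base, since $\operatorname{Ext}^2(V_i,V_i)=0$.

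For quantized bundles, $R\Gamma$ has finitely generated cohomology. It commutes with derived base change, because each graded piece can be computed modulo a power of $\hbar$. Generic freeness applies to all our algebras, since their associated graded rings are commutative and finitely generated.

Fix an ample $\theta\in\Lambda^+$ and homogeneous sections $z_0,\dots,z_s$ of $\mathcal O(\theta)$ defining an immersion $X_R\to\mathbb P^s_R$. We include among them a base point free set of sections, together with their products with generators of $R[Y]$. Near any point, a function $f\in k[Y]$ of degree at most $m$ is then a form of degree $m$ in the $z_a$, divided by a nonvanishing $z_b^m$. Let $D$ bound the degrees of the closures of all $X_k$ in $\mathbb P^s$. Bézout's theorem gives, for $f\neq 0$,
$$\operatorname{ord}_v f\le Dm\qquad\text{for every }v\in X(k).\tag{2.1}$$

### 2.3. Generic sequences

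A sequence of modular points $R\to k_j$ is *generic* if each nonzero element of $R$ has nonzero image for all large $j$. As $R$ is countable, a statement that fails over every localization $R[1/f]$ fails along some generic sequence.

Given a generic sequence, fix a nonprincipal ultrafilter. Limits and the words "almost all $j$" refer to it. The ultraproduct of the $k_j$ is algebraically closed, contains $R$, and has the cardinality of the continuum. We identify it with $\mathbb C$ over $R$. A sequence $\lambda_j\in\Lambda$, viewed in $\mathfrak P(k_j)$, then defines a point $\lambda_\infty\in\mathfrak P(\mathbb C)$.

For any finitely generated ring $R'$ with $R\subset R'\subset\mathbb C$, the inclusion into $\mathbb C$ comes from homomorphisms $R'\to k_j$, defined for almost all $j$. So finitely generated modules, ideals and perfect complexes over $A_{\lambda_\infty}$ have reductions over $A_{\lambda_j,k_j}$. By generic freeness, any finite collection of exact sequences, Tor modules and cohomology modules of quantized bundles is compatible with reduction for almost all $j$. We often omit the index $j$.

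## 3. The $p$-centre

In this section we work at a modular point. Let $\widetilde{\mathcal X}\to\mathcal X$ be the torus torsor with structure sheaf $\widetilde{\mathcal O}=\mathcal Q/\hbar$. Its Poisson bracket is nondegenerate, because the fibres of $\mathcal X\to\mathfrak P$ are symplectic and $\{a,u\}=a(\eta)u$.

Let $\widetilde\Omega$ be the bundle on $\mathcal X$ of invariant 1-forms on $\widetilde{\mathcal X}$. It is an extension of $\mathcal O\otimes\Lambda$ by $\Omega^1_{\mathcal X}$. The symplectic form identifies invariant vector fields of degree $i$ with sections of $\widetilde\Omega$ of degree $i+\ell$.

**Lemma 3.1.** *The spaces $H^0(\widetilde\Omega^{\otimes2})$ and $H^1(\widetilde\Omega)$ vanish in negative degrees.*

*Proof.* This is a weight argument as in [T]. The Białynicki-Birula cells stratify $\mathcal X$. For the cell $U$ over a fixed component $F$, write $\Omega^1_{\mathcal X}|_F=N_+\oplus N_0\oplus N_-$ according to the sign of the degree.

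On the open cell $N_-=0$, which proves the first claim. For any cell, the local cohomology $H^*_U(\Omega^1_{\mathcal X})$ is filtered by subquotients of
$$H^*\big(F,\ \Omega^1_{\mathcal X}|_F\otimes\det N_-^*\otimes\operatorname{Sym}(N_+\oplus N_-^*)\big).$$
All degrees here are nonnegative. So $H^1(\Omega^1_{\mathcal X})$ vanishes in negative degrees. The second claim follows since $H^1(\mathcal O)=0$. ∎

**Proposition 3.2.** *The centre of $\mathcal Q$ is isomorphic to $\widetilde{\mathcal O}^p[[\hbar]]$, compatibly with both gradings, with $\sigma$, and with reduction modulo $\hbar$. For $a\in\Lambda^*$, the function $a^p$ corresponds to $a^p-\hbar^{p-1}a\in\mathcal Q_0$.*

*Proof. Step 1: lifting.* The Poisson centre of $\widetilde{\mathcal O}$ is $\widetilde{\mathcal O}^p$. Suppose that, on affine open sets, every $f\in\widetilde{\mathcal O}^p$ has a lift $u$ that is central modulo $\hbar^m$. This holds for $m=2$. Then $\hbar^{-m}\operatorname{ad}u$ induces a Poisson vector field, that is, a closed 1-form. Let $o(f)$ be its class modulo exact forms. By Cartier's isomorphism, $o(f)$ is a 1-form on the Frobenius twist $\widetilde{\mathcal X}'$.

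This class does not depend on $u$. Indeed, suppose $\hbar^ig$ is central modulo $\hbar^m$, with $1\le i\le m-2$. Then $g$ reduces to a Poisson central element. Subtracting from $g$ a lift of that element which is central modulo $\hbar^m$ increases $i$, and does not change $\operatorname{ad}(\hbar^ig)$ modulo $\hbar^{m+1}$. So we may assume that two lifts differ by $\hbar^{m-1}g$, which contributes an exact form.

The map $o$ is a derivation. It is therefore a torus-invariant section of $T\otimes\Omega^1$ on $\widetilde{\mathcal X}'$. It has degree $(1-m)\ell$ for the grading induced from $\widetilde{\mathcal O}$, in which all degrees are multiples of $p$. Replacing $u$ by $\sigma(u)$ gives $o=(-1)^{m+1}o$. Thus $o=0$ unless $m-1=2pi$ for some $i\ge1$.

In that case, after undoing the Frobenius twist, $o$ is a section of $\widetilde\Omega^{\otimes2}$ of degree $(1-2i)\ell<0$. It vanishes by Lemma 3.1. So in all cases a correction of $u$ by a multiple of $\hbar^{m-1}$ is central modulo $\hbar^{m+1}$. In the limit we obtain a central lift.

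*Step 2: triviality.* By Step 1, the $\sigma$-invariant part of the centre is a flat equivariant deformation of $\widetilde{\mathcal X}'$ over $k[[\hbar^2]]$. The obstruction to trivializing it at order $\hbar^{2m}$ lies in $H^1$ of the sheaf of invariant vector fields, in degree $-2m\ell$. This group vanishes unless $m=pi$. In that case it is the degree $(1-2i)\ell$ part of $H^1(\widetilde\Omega)$, which is zero.

*Step 3.* The element $a^p-\hbar^{p-1}a$ is central by (F3). It is $\sigma$-invariant and has degree $p\ell$. Write it as $\sum\hbar^{2m}f_m$ with $f_m\in k[\mathcal X]^p$. A nonzero $f_m$ has degree $(p-2m)\ell$, which must be a nonnegative multiple of $p$. So $m=0$. ∎

By the graded form of Grothendieck's existence theorem, each $\mathcal Q_\eta$ comes from an equivariant vector bundle on $\mathcal X'\times\mathbb A^1_\hbar$. Likewise, quantized bundles come from vector bundles on $X'\times\mathbb A^1_\hbar$. Local freeness and exactness can be checked at $\hbar=0$, since every nonempty closed $\mathbb G_m$-stable subset meets that locus. Specialization at $\hbar=1$ now means restriction.

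In this way $\mathcal Q_0$ gives an algebra $\mathcal D$ of rank $p^{2n}$ on
$$\mathcal Z=\mathcal X'\times_{\mathfrak P'}\mathfrak P,$$
where $\mathfrak P\to\mathfrak P'$ is the étale Artin–Schreier map with coordinates $a^p-a$. Its fibre at $\lambda\in\Lambda$ is the algebra $\mathcal D_\lambda$ on $X'$.

The algebra $\mathcal D$ is Azumaya. To see this, note that at $\hbar=0$ the endomorphisms of $\mathcal O_{\mathcal X}$ over the relative Frobenius twist are generated by functions and Hamiltonian vector fields. By Nakayama's lemma, near $\hbar=0$ the endomorphisms of $\mathcal Q_0$ are generated by left multiplications and the operators $\hbar^{-1}\operatorname{ad}u$. So the non-Azumaya locus, which is closed and $\mathbb G_m$-stable, lies in $\hbar=0$.

We record three more consequences.

* $A_\lambda$ is finite over the central subalgebra $k[Y']$, whose symbols are the $p$-th powers.
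* $\mathcal D_{\mu+p\eta,\lambda}=\mathcal D_{\mu\lambda}\otimes\mathcal O_{X'}(\eta)$.
* $\mathcal D_0^{\rm op}\cong\zeta^*\mathcal D_0$ for some $\zeta\in\mathbb G_m(k)$. Indeed, compose $\sigma$ with an element of $\mathbb G_m$ sending $\hbar$ to $-\hbar$.

## 4. Localization and alcoves

**Lemma 4.1.** *There is a constant $C_0$ with the following property, over $\mathbb C$ and at all modular points. For every $r\ge1$ and either sign, the right module $\mathcal D_{\mu\lambda}$ is a direct summand, in the derived category, of a complex of sums of modules*
$$\mathcal D_{\mu\pm ir\theta,\lambda}\qquad(1\le i\le C_0),$$
*with at most $C_0$ summands in all. The same holds for left modules.*

*Proof.* We first build a complex on $\mathbb P^s_{\mathbb Q}$, equivariant for the diagonal torus. Start with $K_0=\mathcal O$. Given $K_m$, choose $i_m\ge1$ such that $K_m(i_m)$ is globally generated and has a finite left resolution by sums of bundles $\mathcal O(i)$ with $i\ge0$. Let $K_{m+1}$ be the kernel of a surjection $\mathcal O(-i_m)^{a_m}\to K_m$. Do this for $m\le2n$, and spread out over $R$.

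Pull back along $\phi=(z_0^r:\dots:z_s^r)$. The chosen resolutions show that $\phi^*(K_m(i_m))$ has no higher cohomology on $X$. Hence its homogeneous sections lift to any quantization. We can therefore quantize the surjections and their kernels one after another, starting from $\mathcal D_\mu^\hbar$. This gives an exact sequence
$$0\to\mathcal K\to\mathcal P_{2n}\to\dots\to\mathcal P_0\to\mathcal D_\mu\to0,\qquad \mathcal P_m=\mathcal D_{\mu-i_mr\theta,\mu}^{\,a_m}.$$
Its class lies in $H^{2n+1}(\mathcal K)=0$, so $\mathcal D_\mu$ is a summand of $\mathcal P_\bullet$. Tensoring with $\mathcal D_{\mu\lambda}$ gives the minus sign. The argument also applies to left modules, and dualizing gives the remaining cases. ∎

Write $\lambda\sim\mu$ if $A_{\lambda\mu}A_{\mu\lambda}=A_\lambda$ and $A_{\mu\lambda}A_{\lambda\mu}=A_\mu$. This is an equivalence relation. It implies that each of $\mathcal D_{\lambda\nu}$ and $\mathcal D_{\mu\nu}$ is a summand of a finite sum of copies of the other, and likewise for left modules.

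**Proposition 4.2.** *Fix $\eta\in\Lambda$. There are finitely many pairs $(\alpha,c)\in\Phi\times\mathbb Q$ such that $\lambda\sim\lambda+\eta$ whenever $\alpha(\lambda)\ne c$ in the ground field for all of them. This holds over $\mathbb C$ and, after enlarging $R$, at all modular points.*

*Proof.* Let $\mathbf A_\eta$ be the space of finite global sections of $\mathcal Q_\eta$ modulo $\hbar-1$. Put
$$J=\mathbf A_{-\eta}\mathbf A_\eta\subset\mathbf A_0,\qquad \mathfrak b=J\cap\mathbb C[\mathfrak P].$$
We will show that every component $W$ of the zero set of $\mathfrak b$ lies in a hyperplane $\alpha=c$ with $c\in\mathbb Q$. This suffices. Indeed, $J$ then contains a product of such functions $\alpha-c$, and this inclusion spreads out. It gives $A_{\lambda,\lambda+\eta}A_{\lambda+\eta,\lambda}=A_\lambda$ off these hyperplanes. The same argument applies to $-\eta$.

Define $J_k$ and $\mathfrak b_k$ in the same way at a modular point. We may assume that $J_k$ is the reduction of $J$. The algebra $\mathbf A_0/J$ has nonzero fibre at the generic point of $W$. By generic freeness over $R[W]$, the ideal $\mathfrak b_k$ vanishes on $W_k$. It also contains the reduction of $\mathfrak b$. So, after enlarging $R$, $W_k$ is a component of the zero set of $\mathfrak b_k$.

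The ideal $J_k$ is the trace ideal of the right $\mathcal D$-module $\mathcal G=\mathcal Q_\eta|_{\hbar=1}$. Over the open set $\prod(\alpha^p-\alpha)\neq0$, the scheme $\mathcal Z$ is affine and $\mathcal G$ is a progenerator. Hence $\mathfrak b_k$ contains a power of this product, and some $\alpha$ is constant on $W_k$. As this holds at all modular points, some $\alpha$ is constant on $W$. Let $c$ be its value. We may assume $c\in R$.

The pair $(\mathcal D,\mathcal G)$ is infinitesimally rigid. Indeed, $H^1(\mathcal D/\mathcal O)=0$ because $H^1(\mathcal D)=H^2(\mathcal O)=0$, and $\operatorname{Ext}^1_{\mathcal D}(\mathcal G,\mathcal G)=H^1(\mathcal D)=0$.

The action of $1+t\in\mathbb G_m(k[t]/t^m)$ on $\mathcal X'$ and $\mathfrak P'$ lifts uniquely to the étale covers $\mathcal Z$ and $\mathfrak P$. By rigidity it preserves the pair $(\mathcal D,\mathcal G)$ up to isomorphism. In the limit we get an automorphism $g$ of $k[\mathfrak P][[t]]$ that preserves $\mathfrak b_k[[t]]$.

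Since $g$ is the identity modulo $t$, it fixes each minimal prime of this ideal. In particular it fixes $\mathfrak p[[t]]$, where $\mathfrak p$ is the ideal of $W_k$. Now
$$\alpha^p-\alpha-(c^p-c)\in\mathfrak p,\qquad g(\alpha^p-\alpha)=(1+t)^\ell(\alpha^p-\alpha).$$
It follows that $c^p=c$ in $k$.

This holds at all modular points. So $c$ is algebraic, and almost all primes of $\mathbb Q(c)$ have degree one. By Chebotarev's theorem, $c\in\mathbb Q$. ∎

Call $\lambda$ *regular* if it avoids the hyperplanes of Proposition 4.2 for all $\eta=\pm\theta_i$ and all $\eta=i\theta$ with $|i|\le C_0$.

**Proposition 4.3.** *If $\lambda$ is regular, then $R\Gamma:D^b(\operatorname{Coh}\mathcal D_\lambda)\to D^b(A_\lambda\text{-mod})$ is an equivalence, and every object of the target is perfect. The same holds for right modules.*

*Over $\mathbb C$, if $\lambda+i\theta$ is regular for all $i\ge0$, the equivalence for left modules is t-exact.*

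*Proof.* By Lemma 4.1 with $r=1$ and induction, the thick subcategory generated by $\mathcal D_\lambda$ contains every $\mathcal D_{\lambda,\lambda+i\theta}$. By Serre's theorems, each coherent module is a quotient of a finite sum of these with $i\gg0$. (In characteristic $p$, take $i$ divisible by $p$.)

Ext groups between coherent modules vanish above degree $4n$. So a coherent module is a summand of a truncation of such a resolution, and $\mathcal D_\lambda$ generates. Since $R\Gamma(\mathcal D_\lambda)=A_\lambda$, the functor $R\Gamma$ is an equivalence onto the perfect complexes.

A finitely generated module $L$ is a summand of $R\Gamma(\tau_{\ge-m}(\mathcal D_\lambda\otimes^L L))$ for large $m$. It is therefore perfect.

Under the last hypothesis, $\lambda\sim\lambda+i\theta$ for all $i\ge0$. So every coherent module has a resolution by free modules of finite rank. Finite cohomological dimension then forces higher cohomology to vanish. ∎

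Let $N$ be a common denominator of the numbers $c$ in the definition of regularity. This defines $\Sigma$.

If $\lambda\in\Lambda$ and $\alpha(\lambda)=c$ in $k$, then $\alpha(\lambda)\in c+\frac pN\mathbb Z$. So non-regular parameters lie within a bounded distance of $p\Sigma$. Choose $C_1$ large. Any two elements of $\Delta_p$ are then joined by a path of regular parameters with steps $\pm\theta_i$, staying near the segment between them. Hence **all elements of $\Delta_p$ are regular and equivalent**.

## 5. A lower bound, splitting and Riemann–Roch

We work at a modular point. From now on, constants do not depend on the modular point, on $y$, or on the module.

The next argument is in the spirit of Joseph's proof of Bernstein's inequality. The restriction to degrees below a small multiple of $p$ also appears in Etingof's argument in [BL, §4.3].

**Proposition 5.1.** *There is $c>0$ with the following property. If $r\le p$ and $\lambda\sim\lambda+i\theta$ for $|i|\le r$, then every nonzero $A_\lambda$-module has dimension at least $cr^n$.*

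*Proof.* Put $m=\lfloor r/((4n+2)D)\rfloor$. Let $a\in A_\lambda$ be nonzero of filtration degree at most $m$. We show that $A_\lambda aA_\lambda=A_\lambda$. Put
$$J_i=A_{\lambda+i\theta,\lambda}\,a\,A_{\lambda,\lambda-i\theta},\qquad \operatorname{gr}J_i\subset H^0(X,\mathcal O(2i\theta)).$$

Let $u\in J_i$ have symbol $f$, and let $z,w$ be among the sections $z_b$. Choose homogeneous lifts
$$z',w'\in A_{\lambda+(i+1)\theta,\lambda+i\theta},\qquad z'',w''\in A_{\lambda-i\theta,\lambda-(i+1)\theta}.$$
Trivialize all these bimodules locally by the powers of one invertible section of $\mathcal Q_\theta$. The leading terms of $z'uw''-w'uz''$ cancel. The next term is an element of $\operatorname{gr}J_{i+1}$ of the local form
$$w\{z,f\}-z\{w,f\}+gf=w^2\{z/w,f\}+gf,$$
where $g$ is a regular function.

Fix a point $v$, and choose $w$ with $w(v)\neq0$. The Hamiltonian vector fields of the functions $z/w$ span $T_vX$. So if $0<\operatorname{ord}_vf<p$, one of these new symbols has order exactly $\operatorname{ord}_vf-1$. Starting from the symbol of $a$ and using (2.1), we find that $\operatorname{gr}J_i$ has no base points for $i=Dm$.

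Put $\mathcal L=\mathcal O(2i\theta)$ for this $i$. Nonnegative powers of $\mathcal L$ have no higher cohomology, and $X$ has cohomological dimension at most $2n$. The Koszul complex of a base point free subspace therefore gives
$$H^0(\mathcal L^{2n})\cdot\operatorname{gr}J_i=H^0(\mathcal L^{2n+1}).$$
Put $\lambda'=\lambda+(4n+1)i\theta$ and $\lambda''=\lambda-i\theta$. We obtain $A_{\lambda'\lambda}\,a\,A_{\lambda\lambda''}=A_{\lambda'\lambda''}$. Multiply by $A_{\lambda\lambda'}$ on the left and by $A_{\lambda''\lambda}$ on the right. As $\lambda'\sim\lambda\sim\lambda''$, this gives $A_\lambda aA_\lambda=A_\lambda$.

Thus the $m$-th filtered piece of $A_\lambda$ injects into $\operatorname{End}L$ for every nonzero module $L$. That piece has dimension at least a positive constant times $(m+1)^{2n}$. ∎

Let $X^h_y$ be the base change of $X'$ to the henselization of $Y'$ at $y$.

**Proposition 5.2.** *For large $p$, every $\mathcal D_\lambda$ with $\lambda\in\Lambda$ splits on every $X^h_y$. Every simple $A_\lambda$-module has dimension at most $p^n$.*

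*Proof.* Let $L$ be a simple module supported at $y$. Idempotents lift over a henselian ring, so the projective cover of $L$ is given by an idempotent $\epsilon$. On $X^h_y$, the module $\mathcal D_\lambda$ contains $\dim L$ copies of $\mathcal D_\lambda\epsilon$ as a summand.

The rank of $\mathcal D_\lambda\epsilon$ is $p^nb$ for an integer $b\geq 1$. Hence $b\dim L\le p^n$. The algebra $\epsilon\mathcal D_\lambda\epsilon$ is Azumaya of degree $b$, and is Brauer equivalent to $\mathcal D_\lambda$.

Now take $\lambda/p$ close to a fixed point of an alcove. Proposition 5.1 applies with $r$ proportional to $p$, so $b$ is bounded. For large $p$ the Brauer class is killed by the coprime integers $b$ and $p^n$, so it is trivial. All the $\mathcal D_\lambda$ are Morita equivalent over $X'$, so they all split. ∎

Call two classes in $K(X_y^h)_{\mathbb Q}$ *numerically equivalent*, written $\equiv$, if their tensor products with every object of $\mathcal C_y$ have equal Euler characteristics. For line bundles this can be tested on curves in the fibre, by Kleiman's theorem. In particular, $\equiv$ is preserved by taking determinants.

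**Lemma 5.3.** *The algebra $\mathcal D_0$ has a splitting bundle $\mathcal E_0$ on $X^h_y$ with $\mathcal E_0^\vee\equiv\mathcal E_0$.*

*Proof.* For $t\in k^\times$, take a splitting bundle at $ty$ and pull it back to $X^h_y$. Let $\kappa(t)$ be its class up to numerical equivalence and twisting by line bundles.

A splitting at $t_0y$ exists on an étale neighbourhood of that point. So the classes $\kappa(t)$ for $t$ near $t_0$ are represented by a connected flat family of bundles on $\pi^{-1}(y)$. Thus $\kappa$ is locally constant, and hence constant.

Since $\mathcal D_0^{\rm op}\cong\zeta^*\mathcal D_0$, any splitting bundle $\mathcal E$ satisfies $\mathcal E^\vee\equiv\mathcal E\otimes\mathcal L$ for some line bundle $\mathcal L$. Taking determinants gives $\mathcal L\equiv\mathcal N^2$, where
$$\mathcal N=(\det\mathcal E)^{-1}\otimes\mathcal L^{-(p^n-1)/2}.$$
Take $\mathcal E_0=\mathcal E\otimes\mathcal N$. ∎

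For all $\lambda\in\Lambda$, put $\mathcal E_\lambda=\mathcal D_{\lambda0}\otimes_{\mathcal D_0}\mathcal E_0$ and $M_\lambda=R\Gamma(\mathcal E_\lambda\otimes M)$. The equivalence of Proposition 4.3 is $k[Y']$-linear, so parts 1 and 2 of Theorem 3 follow.

If $\lambda\sim\mu$, each of $\mathcal E_\lambda$ and $\mathcal E_\mu$ is a summand of a sum of copies of the other. So the heart $\mathcal H_\Delta\subset\mathcal C_y$ does not depend on $\lambda\in\Delta_p$. Also $\mathcal E_{\lambda+p\eta}=\mathcal E_\lambda\otimes\mathcal O(\eta)$, which gives the periodicity in Theorem 2.

**Proposition 5.4.** *If the right $\mathcal D_\lambda$-module $\mathcal V$ quantizes $V$, then for $M\in\mathcal C_y$,*
$$\chi(\mathcal V\otimes_{\mathcal D_\lambda}\mathcal E_\lambda\otimes M)=p^n\big\langle M,\ \psi(\operatorname{ch}(V)\,e^\lambda\sqrt{\operatorname{td}})\big\rangle.\tag{5.1}$$

*Proof.* Grothendieck–Riemann–Roch for the Frobenius map gives
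$$\operatorname{ch}(\operatorname{Fr}_*V)=p^{2n}\,\psi(\operatorname{ch}(V)\operatorname{td})/\operatorname{td}.$$
By homotopy invariance along $\mathbb A^1_\hbar$, the bundle $\mathcal V\otimes_{\mathcal D_\lambda}\mathcal D_{\lambda0}$ has the class of $\operatorname{Fr}_*(V\otimes\mathcal O(\lambda))$. On $X_y^h$ this bundle equals $(\mathcal V\otimes_{\mathcal D_\lambda}\mathcal E_\lambda)\otimes\mathcal E_0^\vee$.

Taking $\lambda=0$ and $\mathcal V=\mathcal D_0$ gives $[\mathcal E_0]^2\equiv[\operatorname{Fr}_*\mathcal O]$. Classes of nonzero rank are invertible, so a square root of given positive rank is unique. Hence
$$\operatorname{ch}\mathcal E_0\equiv p^n\psi(\sqrt{\operatorname{td}})/\sqrt{\operatorname{td}}.$$
Dividing by this class and applying Riemann–Roch gives (5.1). ∎

The case $\mathcal V=\mathcal D_\lambda$ is the dimension formula of Theorem 3.

## 6. Finiteness and positivity

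Let $\mathsf T$ be the real graded polynomial algebra on the symbols $c_1(\theta_i)$ and $c_i(X)$, modulo terms of degree greater than $2n$. By (F4) and the Adams operations, there are linear forms $q_i$ on $\mathsf T$, defined over $\mathbb Q$, with
$$\gamma=\sum_i q_i(\gamma)\operatorname{ch}(V_i)\quad\text{in }CH^*(X)_{\mathbb R}.\tag{6.1}$$
These are finitely many identities in K-theory. After enlarging $R$, they hold at all modular points.

**Proposition 6.1.** *Fix $\Delta$. Let the modular point, the point $y$ and the simple object $M\in\mathcal H_\Delta$ vary. Then only finitely many functionals $\langle M,\cdot\rangle$ on $\mathsf T$ occur.*

*Proof.* By (6.1) and the integrality of $\chi(M\otimes V_i)$, the functionals lie in a fixed lattice. We show that they are bounded.

Fix $x_0\in\Delta$, and let $\lambda$ be a lattice point nearest to $px_0$. Choose $\delta>0$ so small that, with $r=\lfloor\delta p\rfloor$, we have $\lambda+m\theta\in\Delta_p$ for $|m|\le C_0r$.

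Let $h(m)$ be the total dimension of $H^*(M_{\lambda+m\theta})$. By Proposition 5.2, $h(m)\le p^n$ for $|m|\le C_0r$. By Lemma 4.1, for either sign,
$$h(m)\le C_0\max_{1\le i\le C_0}h(m\pm ir).$$
Hence $h(m)\le C_0^{1+|m|/r}p^n$ for all $m$. Taking $m=pb$ shows that $\dim H^*(\mathcal E_\lambda\otimes M\otimes\mathcal O(b\theta))=O(p^n)$ for each fixed integer $b$.

Over $R$, each $V_i$ lies in the thick subcategory generated by the $\mathcal O(b\theta)$. Therefore the numbers
$$p^{-n}\chi(\mathcal E_\lambda\otimes M\otimes V_i)=\big\langle M,\ \operatorname{ch}(V_i)\,e^{\lambda/p}\psi\sqrt{\operatorname{td}}\big\rangle$$
are bounded. The element $e^{\lambda/p}\psi\sqrt{\operatorname{td}}\in\mathsf T$ has bounded inverse, so (6.1) finishes the proof. ∎

There are finitely many alcoves modulo $\Lambda$. After localizing $R$, we may therefore assume that every functional that occurs also occurs along a generic sequence.

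**Corollary 6.2.** *We have $Z_x(M)>0$ for $x\in\Delta$ and $0\neq M\in\mathcal H_\Delta$.*

*Proof.* We may assume that $M$ is simple. Realize its functional along a generic sequence, and choose $\lambda=px+O(1)$. The dimension formula gives $Z_x(M)=\lim p^{-n}\dim M_\lambda$. This is positive by Proposition 5.1. ∎

## 7. Goldie ranks and dimension growth

Fix a generic sequence, parameters $\lambda_j\in\Lambda$, and simple $A_{\lambda_j,k_j}$-modules $L_j$. Put $A=A_{\lambda_\infty}$. The *limit annihilator* $P\subset A$ is the ideal of elements whose reductions kill $L_j$ for almost all $j$.

If an ideal $I$ is not contained in $P$, then $I_jL_j=L_j$ for almost all $j$. Hence $P$ is prime. Put
$$B=A/P,\qquad d=\tfrac12\operatorname{GKdim}B,\qquad e=n-d.$$

**Lemma 7.1.** *There is $C$ such that $\dim L_j\le Cp_j^d$ for almost all $j$.*

*Proof.* By Noether normalization, $\operatorname{gr}B$ is generated by some number $m$ of elements over a graded polynomial subring $\mathbb C[f_1,\dots,f_{2d}]$. This persists under reduction. The $f_i^p$ lift to central elements, which act on $L$ by scalars. So $(\dim L)^2\le mp^{2d}$. ∎

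Let $Q$ be the Goldie quotient ring of $B$. For a finitely generated right $B$-module $U$, put
$$\operatorname{rk}_PU=\operatorname{length}(U\otimes_BQ)/\operatorname{length}(Q).$$
The next lemma adapts the uniqueness of rank functions on simple Noetherian rings [JL, Proposition 4.2]. The idea goes back to Stafford's work on generating torsion modules.

**Lemma 7.2.** *For a perfect complex $T$ of right $A$-modules,*
$$\lim\frac{\dim H^i(T_j\otimes^LL_j)}{\dim L_j}=\operatorname{rk}_PH^i(T\otimes^L_AB).$$

*Proof.* Put $r(U)=\lim\dim(U_j\otimes L_j)/\dim L_j$. This function is additive on direct sums and subadditive on right exact sequences, and $r(B)=1$. It vanishes on unfaithful modules, by the definition of $P$.

We claim that it vanishes on torsion modules. If not, the Noetherian property gives a torsion module $U$ with $r(U)>0$, all of whose proper quotients have $r=0$. This $U$ is faithful. The annihilators of its elements are essential right ideals, so their finite intersections are nonzero. We can therefore choose $u_1,\dots,u_m\in U$ with
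$$u_i\cdot\bigcap_{i'<i}\operatorname{ann}(u_{i'})\ne0\qquad\text{for all }i.$$
Then $U^m/(u_1,\dots,u_m)B$ is filtered by proper quotients of $U$. So $m\,r(U)\le1$ for every $m$, a contradiction.

Let $\mathfrak E$ be the ultraproduct of the rings $\operatorname{End}L_j$, modulo the elements of rank $o(\dim L_j)$. For regular $b\in B$ we have $r(B/bB)=0$, so $b$ is invertible in $\mathfrak E$. Hence $B\to\mathfrak E$ extends to $Q$.

The normalized rank of matrices over $\mathfrak E$ now extends $r$ to an additive function on finitely generated $Q$-modules. Since $Q$ is simple Artinian, $r=\operatorname{rk}_P$.

Finally, represent $T$ by a bounded complex of finitely generated projectives, and put $G^i=\operatorname{coker}(T^{i-1}\to T^i)$. For any left module $L$, the sequence
$$0\to H^i(T\otimes L)\to G^i\otimes L\to T^{i+1}\otimes L\to G^{i+1}\otimes L\to0$$
is exact. Apply this to $L_j$ and to $Q$, and use $r=\operatorname{rk}_P$. ∎

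**Proposition 7.3.** *Let $x,\xi\in\Lambda_{\mathbb R}$ satisfy $x+t\xi\in\Delta$ for small $t>0$. Suppose that $\lambda_j\in\Delta_{p_j}$ and that $\lambda_j-p_jx$ is bounded. Write $L=M_\lambda$, with $M\in\mathcal H_\Delta$ simple. Then:*

1. *for almost all $j$, the polynomial $Z_{x+t\xi}(M)$ vanishes at $t=0$ to order exactly $e$;*
2. *$0<\lim p^{-d}\dim L<\infty$;*
3. *if $\xi\in\Lambda$, then $\lim\chi(M_{\lambda+m\xi})/\dim L$ is a polynomial in $m$ of degree $e$, with positive leading coefficient.*

*Proof. Step 1: a functional determined by $P$.* Put $\delta_j=\lambda_j-p_jx$, and define functionals on $\mathsf T$ by
$$\rho_j(\gamma)=p^n\langle M,e^x\psi\gamma\rangle/\dim L.$$
By localization, $\mathcal E_\lambda\otimes M=\mathcal D_\lambda\otimes^LL$. So (5.1) and (6.1) give
$$\rho_j\big(\gamma\,e^{\delta_j}\sqrt{\operatorname{td}}\big)=\sum_iq_i(\gamma)\,\frac{\chi(R\Gamma(\mathcal V_i)\otimes^LL)}{\dim L}.$$
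The parameter $\lambda_\infty$ is regular, so the complexes $R\Gamma(\mathcal V_i)$ are reductions of perfect complexes over $A$. By Lemma 7.2, the $\rho_j$ converge to a finite functional $\rho$. For given $x$ and $(\lambda_j)$, **this functional depends only on $P$**.

The Taylor coefficients of $Z_{x+t\xi}(M)$ are $a_i(M)/i!$, where $a_i(M)=\langle M,e^x\xi^i\rangle$. By Proposition 6.1, $a_i(M)$ is constant for almost all $j$. We have
$$\rho(\xi^i)=\lim\frac{p^{n-i}a_i(M)}{\dim L}.\tag{7.1}$$
Since this limit is finite, Lemma 7.1 gives $a_i(M)=0$ for $i<e$.

*Step 2: computing $\rho$ with a general module.* The reduction of $B$ has support of dimension $2d$ in $Y'$. The finitely many primes strictly containing $P$ give supports of smaller dimension. By semismallness, the locus where the fibres of $\pi$ have dimension greater than $e$ also has dimension less than $2d$.

Choose $\tilde y_j$ in the support of $B_j$, outside all these subsets. Choose a simple $B_j$-module supported at $\tilde y_j$, and let $\widetilde M$ be the corresponding object of the heart. These modules again have limit annihilator $P$. So they define the same $\rho$.

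The support of $\widetilde M$ has dimension at most $e$. Hence $\rho$ vanishes in degrees greater than $e$, and $a_i(\widetilde M)=0$ for $i>e$. By Step 1, also $a_i(\widetilde M)=0$ for $i<e$. Corollary 6.2 now forces $a_e(\widetilde M)>0$. Applying (7.1) and Lemma 7.1 to $\widetilde M$ gives $\rho(\xi^e)>0$.

*Step 3: conclusion.* Apply (7.1) to $M$ with $i=e$. The limit is finite and positive. So $a_e(M)>0$ and $p^{-d}\dim L\to a_e(M)/\rho(\xi^e)$. This proves parts 1 and 2.

By (5.1), the limit in part 3 is $\rho(e^{m\xi+\delta}\sqrt{\operatorname{td}})$, where $\delta=\lim\delta_j$. Its leading term is $\rho(\xi^e)m^e/e!$. ∎

### Proof of Theorem 1

Enlarge $R$ so that the finitely many primes of $A_\lambda$ are defined over it. By §2.3, it suffices to consider simple modules $L_j$ along a generic sequence. A prime annihilates almost all $L_j$ exactly when it is contained in the limit annihilator $P$. So $P$ is the required largest ideal. Lemma 7.1 gives the upper bound. We must show that $\lim p^{-d}\dim L>0$.

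The residue of $p_j$ modulo the denominator of $\lambda$ is constant for almost all $j$. So there is an integer $u$ with $\lambda_j=(up_j+1)\lambda\in\Lambda$. Then $\lambda_\infty=\lambda$. Put $x=u\lambda$.

For a large fixed $m$, the parameters $\nu_j=\lambda_j+m\theta$ satisfy the hypotheses of Proposition 7.3 with $\xi=\theta$. In particular they are regular, although $\lambda$ need not be. Localization at $\nu$ gives an isomorphism of bimodules
$$R\Gamma(\mathcal D_{\lambda\nu})\otimes^L_{A_\nu}A_{\nu\lambda}\cong A_\lambda.$$
Put $H^a=H^a(\mathcal D_{\lambda\nu})$. Tensoring with $L$ shows that $L$ is a subquotient of $\operatorname{Tor}_b^{A_\nu}(H^a,L')$, for some composition factor $L'$ of $\operatorname{Tor}_i^{A_\lambda}(A_{\nu\lambda},L)$, with $b+i=a\le2n$.

Reducing the first terms of a free resolution of $A_{\nu\lambda}$ gives $\dim L'\le C\dim L$. Let $P'$ be the limit annihilator of the $L'_j$, and put $2d'=\operatorname{GKdim}A_\nu/P'$. Proposition 7.3 gives $\lim p^{-d'}\dim L'>0$. It remains to show that $d\le d'$.

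Over $\mathbb C$, the bimodules $U_c=\operatorname{Tor}^{A_\nu}_c(H^a,A_\nu/P')$ are finitely generated on both sides. So their left and right Gelfand–Kirillov dimensions agree [KL, Chapter 5], and are at most $2d'$. Let $I_c$ be the left annihilator of $U_c$. Then $A_\lambda/I_c$ embeds in a finite sum of copies of $U_c$, so it has dimension at most $2d'$.

By the change of rings spectral sequence, $L$ is a subquotient of $\operatorname{Tor}^{A_\nu/P'}_{b-c}(U_c,L')$ for some $c\le b$. Hence $I_c\subset P$, and $d\le d'$. ∎

## 8. Wall-crossing

Fix $x$ and an ample class $\xi$. The alcoves $\Delta^\pm$ do not depend on $\xi$, since $\Phi$ is positive on the ample cone. Write $\operatorname{ord}M$ for the order of $Z_{x+t\xi}(M)$ at $t=0$. Write $H^i_\pm$ for cohomology with respect to the two t-structures.

By positivity, the order of an object of $\mathcal H^\pm$ is the minimum of the orders of its composition factors. So the $\mathcal H_e^\pm$ are Serre subcategories.

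**Proposition 8.1.** *After localizing $R$, the following holds at all modular points, for all $y$, $x$, $\xi$ and $e$.*

1. *If $M\in\mathcal H_e^+$, then $H^i_-(M)\in\mathcal H_e^-$ for all $i$. The same holds with the signs exchanged.*
2. *If $M\in\mathcal H^+_e$ and $i\ne e$, then $H^i_-(M)\in\mathcal H^-_{e+1}$.*

*Proof.* It suffices to treat a simple $M$ of order exactly $e$, together with a composition factor $M'$ of its $i$-th cohomology for the other t-structure.

The assertions depend only on the following data: the pair of alcoves, the polynomials $Z(M)$ and $Z(M')$, and either the value of $i\in\{0,\dots,n\}$ or the fact that $i$ is outside this range. Modulo $\Lambda$ there are finitely many such data, by Proposition 6.1. After one localization of $R$, every datum that occurs also occurs along a generic sequence. We may therefore fix $x$ and $\xi$ and argue along such a sequence.

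Choose lattice points $\lambda_j=p_jx+O(1)$. Put $\nu_j=\lambda_j+m_0\theta$ and $\mu_j=\lambda_j-m_0\theta$, with $m_0$ large and fixed. For each fixed $m\ge0$ and almost all $j$,
$$\nu+m\theta\in\Delta_p^+,\qquad\mu-m\theta\in\Delta^-_p.$$
In particular, $\mu_\infty$ and all the $\nu_\infty+m\theta$ are regular.

*Part 1.* We have $M_\mu=R\Gamma(\mathcal D_{\mu\nu})\otimes^L_{A_\nu}M_\nu$, and the first factor is the reduction of a perfect complex. So $i$ is bounded, hence constant for almost all $j$, and $\dim M'_\mu\le C\dim M_\nu$.

By Proposition 7.3, these two dimensions grow like $p^{n-\operatorname{ord}M'}$ and $p^{n-e}$. Hence $\operatorname{ord}M'\ge e$. The same argument works with the signs exchanged.

*Part 2.* Suppose that $\operatorname{ord}M'=e$. We must show that $i=e$. Put
$$g(m)=\lim\frac{\dim H^i(M_{\mu-m\theta})}{\dim M_\nu}.$$
The module in the numerator has $M'_{\mu-m\theta}$ as a subquotient. The ratio $\dim M'_\mu/\dim M_\nu$ has a positive limit. By Proposition 7.3(3), applied to $M'$ in the direction $-\theta$, there is $c>0$ with
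$$g(m)\ge c\,m^e\qquad\text{for large }m.\tag{8.1}$$

We now bound $g(m)$ from above, working over $\mathbb C$ with the parameters $\mu=\mu_\infty$ and $\nu=\nu_\infty$. Let $P$ be the limit annihilator of the modules $M_{\nu_j}$, and put $B=A_\nu/P$. By Proposition 7.3, $B$ has dimension $2d=2n-2e$.

By Proposition 4.3, localization at $\nu$ is exact. So
$$\mathcal D_{\mu-m\theta,\nu}\otimes^L_{A_\nu}B=\mathcal D_{\mu-m\theta,\nu}/\mathcal D_{\mu-m\theta,\nu}P=:\mathcal B_m$$
is a sheaf. Lemma 7.2 gives $g(m)=\operatorname{rk}_PH^i(\mathcal B_m)$.

For the quotient filtration, $\operatorname{gr}\mathcal B_m=\mathcal F(-m\theta)$. Here $\mathcal F$ is a fixed coherent sheaf supported over the associated variety of $B$. The right $B$-module $H^i(\mathcal B_m)$ has a good filtration whose associated graded is a subquotient of $H^i(X,\mathcal F(-m\theta))$.

Let $\operatorname{mult}$ denote the sum of the lengths at the generic points of the $2d$-dimensional components of the associated variety. If $\operatorname{rk}_PU=a/b$, then $B^a$ embeds in $U^b$. Hence
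$$g(m)\le\operatorname{mult}H^i(X,\mathcal F(-m\theta))\big/\operatorname{mult}(\operatorname{gr}B).$$

Localize at one of these generic points. There $\mathcal F$ has a finite filtration by coherent sheaves $\mathcal F'$ on the fibre, which is a projective scheme over a field. By semismallness the fibre has dimension at most $e$. So $g(m)=0$ unless $0\le i\le e$.

Embed the fibre in $\mathbb P^s$. For large $m$, Serre duality identifies the dual of $H^i(\mathcal F'(-m))$ with $H^0(\mathcal Ext^{s-i}(\mathcal F',\omega_{\mathbb P^s})(m))$. This Ext sheaf has support of dimension at most $i$. So $g(m)=O(m^i)$. Comparing with (8.1) gives $i=e$. ∎

### End of the proof of Theorem 3

By Proposition 8.1(1), $\mathcal H^+_e$ and $\mathcal H^-_e$ generate the same subcategory $\mathcal C_e$. Both t-structures restrict to it. They descend to bounded t-structures on $\mathcal C_e/\mathcal C_{e+1}$, because the $\mathcal H^\pm_{e+1}$ are Serre subcategories.

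By Proposition 8.1(2), the first quotient heart, shifted by $[e]$, is contained in the second. Nested hearts of bounded t-structures are equal. Together with §5 and Corollary 6.2, this proves Theorem 3. ∎

## 9. Proof of Theorem 2

We lift to characteristic zero by the method of [Ka2]. Assume that $R$ is smooth over $\mathbb Z$, and fix one modular point. The variety $X'$ is the base change of $X_R$ along another homomorphism $R\to k$. Lift this homomorphism to an embedding $R\to W=W(k)$, by sending étale coordinates to algebraically independent elements. Identify an algebraic closure of $W[1/p]$ with $\mathbb C$ over $R$.

Let $\widehat X_W$ be the base change of $X_W$ to the completion of $Y_W$ along the origin. The bundles $\mathcal E_\lambda$, for $y=0$, have no higher self-extensions. By deformation theory and Grothendieck's existence theorem, they lift uniquely to $\widehat X_W$. The lifts again have no higher self-extensions.

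For $\lambda\in\Delta_p$, Nakayama's lemma shows that the lift of $\mathcal E_\lambda^\vee$ is a tilting generator. This persists after extension of scalars. So $M\mapsto R\Gamma(\mathcal E_\lambda\otimes M)$ defines a bounded t-structure on $\mathcal C$, as in [Ka2, Lemma 1.2]. Its heart $\mathcal H_\Delta$ consists of the finite-dimensional modules over $\operatorname{End}(\mathcal E_\lambda)\otimes_W\mathbb C$ supported at the origin. Independence of $\lambda\in\Delta_p$ and periodicity follow from the uniqueness of lifts.

An object $M$ of this heart is a module over a quotient of $\operatorname{End}\mathcal E_\lambda$ that is finite over $W$. So it has a lattice $M^\circ$ over the ring of integers of a finite extension of $W[1/p]$. The reduction $\overline M$ lies in the modular heart. Euler characteristics are preserved by specialization, so $Z(\overline M)=Z(M)$. Positivity follows from Corollary 6.2.

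Finally, let $M\in\mathcal H^+$, and let $\varpi$ be a uniformizer. The long exact sequence for multiplication by $\varpi$ embeds $H^i_-(M^\circ)/\varpi$ in $H^i_-(\overline M)$. So the reduction of a lattice in $H^i_-(M)$ is a subquotient of $H^i_-(\overline M)$. Hence
$$\operatorname{ord}H^i_-(M)\ge\operatorname{ord}H^i_-(\overline M),$$
and likewise with the signs exchanged. Proposition 8.1 therefore holds over $\mathbb C$. The argument at the end of §8 now gives part 2 of Theorem 2. ∎
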